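\documentclass[a4paper,11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{enumerate,amsmath,amsthm,amssymb,hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}

\DeclareMathOperator{\D}{div}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mc}{\mathcal}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\begin{document}

\title{\Large\textbf{\textsc{Blow-Up of Smooth Solutions of the Fractional Stokes-Transport System for all $0<\alpha<1$}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
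\maketitle

\subsubsection*{Abstract}
{\footnotesize We consider a density transported by a Stokes flow with viscosity $(-\Delta)^{\alpha/2}$. Cobb showed that this problem is globally well-posed for $\alpha\geq1$ and locally well-posed for $\alpha<1$. We prove that the threshold is sharp: for every $\alpha\in]0,1[$ and every dimension $d\geq2$, there is an initial datum in $C^\infty_c(\R^d)$ whose solution leaves all H\"older spaces in finite time. No force is applied and there is no boundary. The solution is built from nested pairs of almost flat interfaces. Each pair follows a backward porous medium equation, whose fronts compress the next pair exponentially.}

\paragraph*{\small 2020 Mathematics Subject Classification:}{\footnotesize 35Q35 (primary); 35B44, 76D03, 76D50 (secondary).}
\paragraph*{\small Keywords:}{\footnotesize Stokes-Transport System, Fractional Laplacian, Finite Time Blow-Up, Porous Medium Equation.}

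\section{Introduction}

This article is about the formation of singularities in the active scalar equation
\begin{equation}\label{eq:ST}
\begin{cases}
(\partial_t+u\cdot\nabla)\rho=0\\
(-\Delta)^{\alpha/2}u+\nabla\pi=\rho e_d\\
\D(u)=0,
\end{cases}
\end{equation}
posed on $\R^d$ with $d\geq2$. The velocity is $u=(-\Delta)^{-\alpha/2}\mathbb P(\rho e_d)$, where $\mathbb P$ is the Leray projector. The system describes the sedimentation of a density $\rho$, and links the Stokes-Transport system ($\alpha=2$) to the Incompressible Porous Media equation, or IPM ($\alpha=0$). Its Cauchy theory is due to Cobb \cite{Cobb}, from whom we use two results.
\begin{enumerate}[(A)]
\item (\cite[Theorems 1.4 and 4.1]{Cobb}) If $\alpha<1$, $s\geq1-\alpha$ and $1\leq p<d/\alpha$, then \eqref{eq:ST} is locally well-posed in $B^s_{\infty,1}\cap L^p$. The solution continues as long as $\|\nabla u\|_{L^\infty}+\|\nabla\rho\|_{L^\infty}$ is integrable in time. When $s=1-\alpha$, integrability of $\|\partial_d\rho\|_{B^{-\alpha}_{\infty,1}}$ is enough.
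\item (\cite[Theorem 1.6]{Cobb}) If $1\leq\alpha\leq d$, then \eqref{eq:ST} is globally well-posed in $\dot B^0_{d/\alpha,1}\cap B^0_{d/(\alpha-1),1}$, with a Lipschitz velocity.
\end{enumerate}
Cobb also bounds the lifespan from below by a multiple of $|\log(1-\alpha)|$ as $\alpha\to1^-$. These results leave open whether the lifespan can be finite when $0<\alpha<1$.

\subsection{Broader Context: Singularities in the IPM Equation}

Much more is known at the endpoint $\alpha=0$ in two dimensions. Kiselev and Yao \cite{KY} proved infinite time growth of Sobolev norms. C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} obtained finite time blow-up with a source that is smooth in space, and Alp\"oge, Buckmaster and Coiculescu \cite{ABC} made the source smooth in space and time. Recently Zheng \cite{Zheng} and Dai \cite{Dai} removed the source on $\T^2$.

These blow-up constructions use a cascade in which each layer amplifies an oscillation of much higher frequency. For \eqref{eq:ST}, the growth rate of a wave of frequency $\xi$ carries a factor $|\xi|^{-\alpha}$. Once $\alpha>0$, the wave one wishes to amplify thus grows far more slowly than the errors at low frequency. We know of no earlier blow-up result for smooth, decaying solutions of \eqref{eq:ST} with any $\alpha>0$.

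\subsection{Presentation of the Main Results}

\subsubsection{Finite Time Blow-Up: $0<\alpha<1$}

\begin{thm}\label{t:main}
Consider $d\geq2$ and $\alpha\in]0,1[$. There exist $\rho_0\in C^\infty_c(\R^d)$ and $T\in]0,+\infty[$ such that the solution of \eqref{eq:ST} with datum $\rho_0$ is smooth on $[0,T[\times\R^d$, is supported in a fixed ball, and satisfies
\begin{equation*}
\forall\varepsilon\in]0,1[,\qquad\lim_{t\to T^-}\|\rho(t)\|_{C^\varepsilon}=+\infty.
\end{equation*}
In particular, its lifespan is $T$ in each of the spaces in {\rm(A)}, and
\begin{equation*}
\int_0^T\|\nabla u\|_{L^\infty}\dd t=\int_0^T\|\partial_d\rho\|_{B^{-\alpha}_{\infty,1}}\dd t=+\infty.
\end{equation*}
\end{thm}

When $1\leq\alpha<d$, the space in (B) contains $C^\infty_c$, and a Lipschitz velocity propagates smoothness. The range of global regularity is therefore determined.

\begin{cor}
Consider $d\geq2$ and $\alpha\in]0,d[$. All data in $C^\infty_c(\R^d)$ generate global smooth solutions of \eqref{eq:ST} if and only if $\alpha\geq1$.
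\end{cor}

\begin{rmk}
For $\lambda>0$ the datum $\lambda\rho_0$ has lifespan $T/\lambda$, so no smallness condition prevents blow-up. Our method does not cover $\alpha=0$, and we do not claim that the logarithmic lower bound of \cite{Cobb} is optimal.
\end{rmk}

\subsubsection{The Mechanism}

The following discussion is heuristic. Take two unstably stratified interfaces $x_d=\pm h(t,x_1)$ of small slope. To leading order, $h$ solves the backward porous medium equation $\partial_th+\partial_1(h^{1+\alpha}\partial_1h)=0$, as in the classical theory of gravity currents \cite{Huppert}. The horizontal velocity on the interfaces and on the plane $x_d=0$ equals its average over the gap multiplied, respectively, by
\begin{equation}\label{eq:kappa}
\kappa_1=\frac{1+\alpha}2<1\qquad\text{and}\qquad\kappa_0=\frac{1+\alpha}{2^\alpha}>1.
\end{equation}
The second inequality holds exactly for $0<\alpha<1$. Because of it, a front of $h$ carries a stagnation point on the plane $x_d=0$, where the fluid is compressed vertically at an exponential rate. The interfaces themselves are only mildly deformed. We place a second, very weak pair of interfaces near this plane. Once compressed to thickness $1/K$, it can evolve at a rate of order $K^{1-\alpha}$, and it compresses a third pair in a much shorter time. Infinitely many such stages fit in a finite time.

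Each stage is violently unstable forward in time. However, the density is monotone wherever its gradient is very large, and this gives a good estimate backward in time. We construct accurate approximate solutions and correct them backward.

Several general ideas are borrowed. Blow-up through a cascade of layers is the strategy of \cite{CMZ}. High order Gevrey approximations with a transported phase, and the use of a one-sided bound to control the backward evolution, appear in \cite{Zheng,Dai}, who credit OpenAI's construction for the Euler equations. Solving backward from times that approach $T$ and concluding by compactness goes back to Merle \cite{Merle}.

\subsubsection{Outline of the paper}

Section \ref{s:states} defines the configurations that pass from one stage to the next. Section \ref{s:PME} studies the porous medium equation, and Section \ref{s:stage} constructs one stage. Section \ref{s:stab} contains the stability estimate and the proof of Theorem \ref{t:main}. Linear estimates are gathered in the Appendix.

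\subsubsection{Notation}

\begin{itemize}
\item Points of $\R^d$ are written $(x,y)\in\R^{d-1}\times\R$, and the index $h$ denotes horizontal components. The mean over $\theta\in\T=\R/2\pi\mathbb Z$ is $\av\cdot$.
\item Constants $C,c>0$, including those in exponents, depend only on $\alpha$ and $d$. Constants $C_m$ may also depend on $m$ and on the exponents $a,b,g,a'$ chosen below, but never on $n$ or $M_0$.
\item All cut-off profiles are of Gevrey class $2$. The function $\chi$ is radial, takes values in $[0,1]$, equals $1$ on the unit ball and vanishes outside the ball of radius $2$.
\item We set $y^{[\alpha]}={\rm sgn}(y)|y|^\alpha$. This function and $|y|^{1+\alpha}$ are continued analytically near $\R\setminus\{0\}$.
\end{itemize}

\section{A Definition of Layered States}\label{s:states}

\subsection{The Velocity Law}

After changing $\rho$ into $-\rho$, the system reads
\begin{equation}\label{eq:main}
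\partial_t\rho+U[\rho]\cdot\nabla\rho=0,\qquad U[\rho]=-(-\Delta)^{-\alpha/2}\mathbb P(\rho e_d).
\end{equation}
We only use densities that are odd in $y$. This symmetry is preserved, and it makes $U_h$ even and $U_d$ odd. The symbol of $U_h$ is $\xi_h\xi_d|\xi|^{-2-\alpha}$, so there are $c_0,c_1>0$ such that
\begin{equation}\label{eq:kernel}
U_h[\rho]=\mc K*\nabla_x\rho,\qquad\mc K(x,y)=\frac{c_0\,y}{(|x|^2+y^2)^{(d-\alpha)/2}},\qquad\int_{\R^{d-1}}\mc K(x,y)\dd x=c_1y^{[\alpha]}.
\end{equation}
We set $c_2=2^{1+\alpha}c_1/(1+\alpha)$. The kernel of $U$ is homogeneous of degree $\alpha-d$, hence locally integrable. By splitting it at a small radius, we get for $w$ supported in a fixed ball and $0<\varepsilon<1$
\begin{equation}\label{eq:interp}
\|w\|_{C^{m-1}}+\|U[w]\|_{C^m}\leq\varepsilon\|w\|_{C^m}+C_m\varepsilon^{-C_m}\|w\|_{L^2}.
\end{equation}

\subsection{Parameters and States}

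We choose large numbers $a$ and $b$, then $g=2+100ab$, then large numbers $a'$ and $M_0$, in this order. Define
\begin{gather*}
M_{n+1}=M_n^b,\qquad\delta_n=M_n^{-a},\qquad s_n=\delta_n^2,\qquad\mu_n=\delta_n^{a'},\\
B_n=\exp(M_{n-1}^{1/20}),\qquad\Lambda_n=\lceil\delta_n^{-1+\alpha/2}\rceil,\qquad E_n=\exp(\Lambda_n^{1/2}).
\end{gather*}
When $n$ is fixed we drop it from $M,\delta,\mu,B,\Lambda,E$. The exponent $a$ is taken so large that each factor $M^C$ below is absorbed by the positive power of $\delta$ that comes with it. We take $b>a+20C_0+3$, where $C_0=C_0(\alpha)$ comes from Proposition \ref{p:PME}. The exponent $a'$ is fixed in Lemma \ref{l:velocity}.

The $i$-th pair of interfaces has labels near $\pm s_i$, width $\delta_i^3$ and strength $1/B_i$. With $\varphi\geq0$ a bump of integral $1$ supported in $[-1,1]$, we set
\begin{equation*}
R_i'(s)=\frac1{B_i\delta_i^3}\,\varphi\Big(\frac{|s|-s_i}{\delta_i^3}\Big),\qquad R'_{\geq n}=\sum_{i\geq n}R_i',\qquad R(s)=\chi(s)\int_0^sR'_{\geq1}.
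\end{equation*}
Since $\sum_jX^j/j!^{g-2}\leq\exp((g-2)X^{1/(g-2)})$, the choice of $g$ gives
\begin{equation}\label{eq:R}
\sum_{j\geq0}j!^{-g}\|\partial^jR_i'\|_{L^\infty}\leq B_i^{-1/2}.
\end{equation}
Thus $R$ is odd and of Gevrey class $g$.

Let $\sigma$ and $Q$ be functions of the labels $z=(x,s)\in\R^{d-1}\times[-3,3]$, even in $s$. They define surfaces $Y$, a label function $S$ and a density $\rho$ (extended by zero) through
\begin{equation}\label{eq:rep}
Y(x,s)=\int_0^se^{\sigma(x,s')}\dd s',\qquad S(x,Y(x,s))=s,\qquad\rho(x,Y(x,s))=R(s)Q(x,s).
\end{equation}

\begin{defi}
A \emph{state of rank $n\geq1$} is such a pair $(\sigma,Q)$, together with a point $\bar x\in\R^{d-1}$, with the following properties:
\begin{enumerate}[(S1)]
\item $|\partial_z^\beta\sigma|+|\partial_z^\beta Q|\leq B_n^{1+|\beta|}\beta!^g$ for all $\beta$, with $Q=1$ for $|x|\leq1$ and $Q=0$ for $|x|\geq2$;
\item $-M_{n-1}^{C_0}\leq\sigma\leq\log B_n$, and $\sigma\geq-\log B_n$ if $|s|\geq s_{n-1}/2$ or $|x|\geq1/2$;
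\item each of $|\nabla_xY|$, $|Y-s|$, $|\bar x|$ and $\sup_{|s|\leq\delta_n}|\sigma(x,s)-\sigma(x,0)|$ is at most $\sum_{0\leq i<n}M_i^{-1}$;
\item $\sigma(\bar x,0)\leq-M_{n-1}^{1/9}$.
\end{enumerate}
\end{defi}

An example of rank $1$ is
\begin{equation}\label{eq:first}
\sigma=-M_0^{1/9}\chi(4x)\chi(s/\delta_1),\qquad Q=\chi(x),\qquad\bar x=0.
\end{equation}
To a state of rank $n$ we attach an inverse thickness $K$, a rate $\gamma$ and a rescaled duration $L$:
\begin{equation*}
K=1/Y(\bar x,s_n),\qquad\gamma=c_2\mu^2K^{1-\alpha}/B,\qquad L=M^3.
\end{equation*}
By (S2)--(S4), $M_{n-1}^{1/9}\leq\log K\leq2M_{n-1}^{C_0}$. So for any fixed $N$, once $M_0$ or $n$ is large enough,
\begin{equation}\label{eq:hier}
\delta^{-N}\leq B,\qquad B^N\leq K,\qquad K^N\leq B_{n+1},\qquad\exp(M^C)\leq E,\qquad E^N\leq e^{\Lambda}.
\end{equation}

A function is called \emph{tame} if its spatial $C^m$ norm is at most $C_mE^{C_m}$ for every $m$, and \emph{negligible} if this norm is at most $C_mE^{C_m}e^{-3\Lambda}$. By interpolation, a tame function whose supremum is at most a fixed power of $E$ times $e^{-4\Lambda}$ is negligible. The next Proposition describes one stage.

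\begin{prop}\label{p:stage}
Consider a state of rank $n$. On an interval $[t_n,t_{n+1}]$ of length $L/\gamma$ there are functions $\bar\sigma,\bar Q$, even in $s$ and $C^1$ in time, such that $\bar Q$ and the functions $\bar Y,S,\bar\rho$ given by \eqref{eq:rep} are tame. We have $\bar Q=1$ for $|x|\leq1$, $\bar Q=0$ for $|x|\geq2$, and $|\bar Y-s|\leq1/4$. With $\bar U=U[\bar\rho]$ and $\bar u(t,x,s)=\bar U_h(t,x,\bar Y)$, the following hold.
\begin{enumerate}[(i)]
\item At time $t_{n+1}$, $(\bar\sigma,\bar Q)$ is a state of rank $n+1$ for a suitable point. At time $t_n$, the functions $\bar\rho$ and $S$ differ from those of the given state by at most $C_mE_{n-1}^{C_m}e^{-M/2}$ in $C^m(|y|\leq5/2)$.
\item The residual $f=\partial_t\bar\rho+\bar U\cdot\nabla\bar\rho$ is negligible. On the set of labels
\begin{equation*}
\Sigma=\{|x|\geq\tfrac12\}\cup\{|s|\leq2\delta^3\}\cup\{||s|-s_n|\leq2\delta^3\}\cup\{|s|\geq\tfrac34s_{n-1}\},
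\end{equation*}
the function $\partial_tS+\bar U\cdot\nabla S$ is negligible, $|\bar u|\leq B^C$ and $|\nabla_x\bar u|\leq M^C\gamma$.
\item The function $G=R'_{\geq n}(S)\partial_yS\geq0$ satisfies, with $\nabla_x\bar Y$ evaluated at $s=S$,
\begin{equation*}
\big|\nabla\bar\rho-G\,(-\nabla_x\bar Y,1)\big|\leq B^C,\qquad\big\|G|\nabla_x\bar Y|^2\big\|_{L^\infty_xL^{1/\alpha}_y}\leq M^C\delta^{\alpha-1}\gamma.
\end{equation*}
\item At each time, $\bar\rho$ varies by at least $1/B$ on some segment of length at most $M^C/K$.
\end{enumerate}
\end{prop}

\section{Exponential Compression in the Porous Medium Equation}\label{s:PME}

In this Section $M$ is large, $L=M^3$ and $\nu=M^{-2}$. The variable $\tau$ runs opposite to physical time. We consider positive solutions on $\T$ of
\begin{equation}\label{eq:PME}
h_\tau=(h^{1+\alpha}h_\theta)_\theta,\qquad\text{that is,}\qquad p_\tau=(1+\alpha)pp_{\theta\theta}+p_\theta^2\quad\text{for }p=\frac{h^{1+\alpha}}{1+\alpha}.
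\end{equation}
Smooth positive data give global smooth solutions, mass is conserved, and the comparison principle holds, also with nonnegative weak solutions \cite{Vazquez}. The logarithmic thickness of a layer moving at $\kappa\in[0,2]$ times the mean velocity is the solution $\zeta_\kappa$ of
\begin{equation}\label{eq:zeta}
\zeta_\tau=\kappa(p_\theta\zeta_\theta+p_{\theta\theta})\quad\text{on }[0,L],\qquad\zeta(L)=\kappa\log h(L).
\end{equation}
We fix the H\"older exponent $\iota=\alpha/8$.

\begin{prop}\label{p:PME}
There are $\tau_0=M^{-C}$ and solutions $h(\tau,\theta;\xi)$ of \eqref{eq:PME}, $\xi\in[0,1]$, with $\av h=1$ and $h(\cdot\,;0)=1$, such that:
\begin{enumerate}[(i)]
\item $c/M\leq p\leq C$ and $p_{\theta\theta}\geq-1/((3+\alpha)(\tau+\tau_0))$;
\item for $0\leq\nu'\leq2\nu$, mean free solutions of $f_\tau-(h^{1+\alpha}f)_{\theta\theta}=F$ satisfy
\begin{equation*}
\sup_\tau e^{\nu'\tau}\|f\|_{C^{2+\iota}}\leq M^C\Big(\|f(0)\|_{C^{2+\iota}}+\sup_\tau e^{\nu'\tau}\|F\|_{C^\iota}\Big);
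\end{equation*}
\item $\log h$ is holomorphic in $(\theta,\xi)$ within distance $M^{-C}$ of $\T\times[0,1]$, and $|h-1|+|\log h|\leq M^Ce^{-2\nu\tau}$ there, with $|h|\geq M^{-C}$;
\item $-M^{C_0-1}\leq\zeta_\kappa\leq C\log M$ for some $C_0=C_0(\alpha)$; moreover $\zeta_\kappa\geq-C\log M$ if $\kappa\leq1$, and $\zeta_0=0$, $\zeta_1=\log h$;
\item for $\xi=1$ there is $\theta_*$ with $\zeta_{\kappa_0}(0,\theta_*)\leq-cM^{1/8}$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{STEP 1: the data.} The Barenblatt solution $h_B$ has pressure
\begin{equation*}
p_B=\frac{(\Theta(\tau)^2-\theta^2)_+}{2(3+\alpha)(1+\tau)},\qquad\Theta(\tau)=(1+\tau)^{1/(3+\alpha)},
\end{equation*}
and is a weak solution on $\T$ for $\tau\leq1$. Let $\hat h$ be the solution whose pressure $\hat p$ starts from $e^{M^{-2}\partial_\theta^2}p_B(0)+C/M$. Since $p_B(0)$ is Lipschitz, we can fix $C$ so that $1/M\leq\hat p(0)-p_B(0)\leq C'/M$. Then $\hat h(0)$ is even, and bounded and holomorphic in a strip of width $c/M$. Its mean $\hat m$ is comparable to $1$. We define $h$ by the datum $1+\xi(\hat h(0)/\hat m-1)$. For $\xi=1$ this gives $h(\tau)=\hat h(\tau/\hat m^{1+\alpha})/\hat m$.

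The function $W=p_{\theta\theta}$ solves $W_\tau=(1+\alpha)pW_{\theta\theta}+2(2+\alpha)p_\theta W_\theta+(3+\alpha)W^2$. The maximum principle gives (i), which is the Aronson--B\'enilan estimate \cite{AB}. It also gives $\hat p_{\theta\theta}\geq-1/((3+\alpha)(1+\tau))$, because this holds initially. By periodicity, $|p_\theta|\leq M^C$ and $|\hat p_\theta|\leq C$.

\medskip
\textbf{STEP 2: regularity.} The function $\Phi=h^{2+\alpha}$ solves $\Phi_\tau=h^{1+\alpha}\Phi_{\theta\theta}$. Lemma \ref{l:Schauder}, applied successively to $\Phi$ and its derivatives, yields $\|h\|_{C^5}\leq M^C$. The energy estimate gives $\|h-1\|_{L^2}\leq Ce^{-c\tau/M}$, whence $\|h-1\|_{C^3}\leq M^Ce^{-c\tau/M}$. For the equation in (ii) we have
\begin{equation*}
\frac{\rm d}{{\rm d}\tau}\|f\|_{\dot H^{-1}}\leq-\frac cM\|f\|_{\dot H^{-1}}+\|F\|_{\dot H^{-1}},
\end{equation*}
and Lemma \ref{l:Schauder} applied to $e^{\nu'\tau}f$ proves (ii).

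For (iii) we use the parameter argument of \cite{Angenent}. Perturb the datum by complex shifts of $\theta$ and $\xi$ of size $M^{-C}$; its mean is unchanged. By (ii) with $\nu'=2\nu$, the perturbed problem is solved by contraction in a ball of radius $M^{-C}$ around $h$. The solution is holomorphic in the shifts, and for real shifts it is the shifted function $h$.

\medskip
\textbf{STEP 3: a formula for $\zeta_\kappa$.} Along a characteristic $\dot\theta=-\kappa p_\theta$, the derivative of $\zeta_\kappa$ is $\kappa p_{\theta\theta}$ and that of $\log p$ is $(1+\alpha)p_{\theta\theta}+(1-\kappa)p_\theta^2/p$. Therefore
\begin{equation}\label{eq:formula}
\zeta_\kappa(\tau)=\kappa\log h(L)-\kappa\int_\tau^Lp_{\theta\theta}=\kappa\log h(\tau)+\frac{\kappa(1-\kappa)}{1+\alpha}\int_\tau^L\frac{p_\theta^2}p.
\end{equation}
The first expression and (i) give the upper bound in (iv). The second gives the rest of (iv).

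\medskip
\textbf{STEP 4: a trapped characteristic.} The last integral in \eqref{eq:formula} is invariant under the rescaling from $h$ to $\hat h$, so we work with $\hat p$ on $0\leq\tau\leq1$. By comparison and conservation of mass, $\hat h\geq h_B$ and $\int(\hat h-h_B)\leq CM^{-1/2}$. Thus $\hat p-p_B$ is nonnegative, has integral at most $CM^{-1/2}$, and is $C$-Lipschitz. Hence $\hat p-p_B\leq C\varepsilon^2$ with $\varepsilon=M^{-1/8}$.

By STEP 1, $\hat p-p_B$ is convex on $[-\Theta,\Theta]$, so its derivative at $\Theta-\varepsilon$ is at most $C\varepsilon$. At this point $-\partial_\theta p_B\geq\Theta'-C\varepsilon$. Since $\kappa_0>1$,
\begin{equation*}
-\kappa_0\,\hat p_\theta(\tau,\Theta-\varepsilon)\geq\kappa_0(\Theta'-C\varepsilon)>\Theta'.
\end{equation*}
Also $\hat p_\theta(\tau,\pi)=0$ by symmetry. The $\kappa_0$-characteristic issued from $\theta_*=1-\varepsilon$ thus stays in $[\Theta-\varepsilon,\pi]$, where $\hat p\leq C\varepsilon$. It travels a distance at least $\Theta(1)-1$. The Cauchy--Schwarz inequality gives $\int_0^1\hat p_\theta^2/\hat p\geq c/\varepsilon$ along it, and \eqref{eq:formula} proves (v).
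\end{proof}

\section{Construction of One Stage}\label{s:stage}

In this Section we prove Proposition \ref{p:stage}. The given state is $(\sigma^0,Q^0,\bar x)$, with surfaces $Y^0$. We set
\begin{equation*}
k=\mu K,\qquad\ell=\delta^{-2g}/k,\qquad r=B^{-4},\qquad\epsilon=\delta^{\alpha/4},\qquad\tau=\gamma(t_{n+1}-t)\in[0,L].
\end{equation*}
The surfaces will oscillate at frequency $k$ within distance $2r$ of $\bar x$. We treat the phase as an independent variable $\theta$ until the last paragraph.

\subsection{The Unknowns}

Let $J_i=\{|s|\leq i\delta^3\}\cup\{||s|-s_n|\leq i\delta^3\}$. We fix two even cut-off functions $\varpi(s)$ and $\kappa(s)$ that vary at scale $\delta^3$. The first equals $1$ on $J_2$ and vanishes outside $J_3$. The second is monotone between the regions where
\begin{equation*}
\kappa=\begin{cases}\kappa_0&\text{for }|s|\leq3\delta^3,\\1&\text{for }4\delta^3\leq|s|\leq s_n-4\delta^3,\end{cases}\qquad\kappa=\begin{cases}\kappa_1&\text{for }||s|-s_n|\leq3\delta^3,\\0&\text{for }|s|\geq s_n+4\delta^3.\end{cases}
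\end{equation*}
From now on $h$, $p$ and $\zeta^0:=\zeta_{\kappa(s)}$ are the functions of Proposition \ref{p:PME} with $\xi=\chi(2(x-\bar x)/r)$.

For a function $f(\tau,z,\theta)$ and $0<\lambda\leq1$ we define
\begin{equation}\label{eq:norm}
f_{\beta,j}=\frac{(\lambda B^{-10})^{|\beta|}(\lambda\varrho(\tau))^j}{\beta!^g\,j!}\,\partial_z^\beta\partial_\theta^jf,\qquad\|f\|_\lambda=\sum_{\beta,j}\sup_{\tau,z,\theta}\mathsf w_j|f_{\beta,j}|.
\end{equation}
Here $\mathsf w_0=1$, $\mathsf w_j=e^{\nu\tau}$ for $j\geq1$, and $\varrho(\tau)=M^{-C_*}(\tau+\tau_0)$ with $C_*=C_*(\alpha)$ from Lemma \ref{l:linear}. The same sum without the term $(\beta,j)=(0,0)$ is denoted by $\|f\|'_\lambda$. The rules for these algebra norms are in Lemma \ref{l:rules}, and we use them freely, also on subsets of labels.

The function $\zeta^0-\kappa\log h$ vanishes at $\tau=L$ and is transported with source $\kappa(\kappa-1)p_\theta^2/((1+\alpha)p)$. So Lemma \ref{l:linear} gives $\|\zeta^0\|_1+\|\zeta^0_\theta\|_1\leq M^C$. We can thus fix $\lambda_0=M^{-C}$ such that
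\begin{equation}\label{eq:lambda0}
\|\log h\|'_{\lambda_0}+\|\zeta^0\|'_{\lambda_0}+\|\sigma^0\|'_{\lambda_0}\leq1/M.
\end{equation}

The unknown $\mc U=(\eta,\zeta,\sigma,Q,\phi)$ consists of complex functions, even in $s$: two fast ones, $\eta(\tau,x,\theta)$ and $\zeta(\tau,z,\theta)$, and three slow ones, $\sigma(\tau,z)$, $Q(\tau,z)$ and $\phi(\tau,x)$. We write
\begin{gather*}
\mc U=(h,\zeta^0,\sigma^0,Q^0,x_1)+\mc V,\qquad\mc V=(\tilde\eta,\tilde\zeta,\tilde\sigma,\tilde Q,\tilde\phi),\\
\tn{\mc V}_\lambda=\sum_{i\leq2}\|\partial_\theta^i\tilde\eta\|_\lambda+\sum_{i\leq1}\|\partial_\theta^i\tilde\zeta\|_\lambda+K^{(1-\alpha)/2}\big(\|\tilde\sigma\|_\lambda+\|\tilde Q\|_\lambda+\|\tilde\phi\|_\lambda\big).
\end{gather*}
For $\lambda_0/2\leq\lambda\leq\lambda_0$ and $r\leq r'\leq3r/2$, let $\mc B(\lambda,r')$ be the set of $\mc V$ such that $\tn{\mc V}_\lambda\leq\epsilon$ and
\begin{equation*}
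\tilde\eta=\tilde\zeta=0\text{ if }|x-\bar x|\geq r',\qquad\tilde\zeta=0\text{ if }|s|\geq2s_n,\qquad\tilde Q=0\text{ unless }1<|x|<2.
\end{equation*}
For $\mc V\in\mc B(\lambda,r')$, the notation $f=O(X)$ means $\|f\|_{\lambda'}\leq CX$ for some $\lambda'\geq\lambda-\lambda_0/(4\Lambda)$. We share this decrease of $\lambda$ among a bounded number of differentiations. By Lemma \ref{l:rules}, \emph{each derivative in $z$ costs a factor $B^{11}$, and each derivative in $\theta$ that is not already controlled by $\tn\cdot$ costs $M^C\Lambda$.}

We now define the surfaces. Let $\psi$ be odd, with $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,+\infty[$. We set $Y^\flat=\int_0^se^\sigma$ and
\begin{gather*}
Y=\int_0^se^{\sigma+\zeta}+y_1\psi(4s/s_n)+y_2\psi(2s/\delta),\qquad H=\partial_sY,\\
y_1=\int_0^{s_n}e^\sigma(\eta-e^\zeta),\qquad y_2=-y_1-\int_0^{2s_n}e^\sigma(e^\zeta-1).
\end{gather*}
The two corrections change $H$ only where $RQ$ is locally constant. They ensure that $Y=\eta Y^\flat$ at $s=s_n$, and that $Y=Y^\flat$ if $|s|\geq\delta$ or $|x-\bar x|\geq r'$. On $J_3$ we have $H=e^{\sigma+\zeta}$.

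\begin{lemma}\label{l:geometry}
For $\mc V\in\mc B(\lambda,r')$ we have $\nabla_xY=O(1/M_0)$ and
\begin{equation}\label{eq:H}
\log H=\sigma^0+\zeta^0+O(M^C\epsilon),\qquad Y=Y^\flat+O(M^C/K).
\end{equation}
If $|x-\bar x|\leq10r$, then $KY^\flat(s_n)=1+O(1/B)$ and
\begin{equation}\label{eq:Y}
KY=\begin{cases}O(M^C)&\text{for }|s|\leq2s_n,\\O(M^C\delta)&\text{for }|s|\leq3\delta^3,\\\eta+O(M^C\delta)&\text{for }|s-s_n|\leq3\delta^3.\end{cases}
\end{equation}
The estimates \eqref{eq:H} and \eqref{eq:Y} may be differentiated once in $\theta$ at no cost.
\end{lemma}

\begin{proof}
For $|x-\bar x|\geq r'$, \eqref{eq:H} is immediate. For $|x-\bar x|\leq10r$ and $|s|\leq\delta$, conditions (S1) and (S3) show that $\sigma=\sigma^0(\bar x,s)+O(1/B)$ and $(Ks_ne^\sigma)^{\pm1}=O(1)$. Proposition \ref{p:PME}(iv) and \eqref{eq:lambda0} give $e^\zeta=O(M^C)$.

On $[0,s_n]$ we have $e^{\zeta^0}=h$ outside a set of measure $8\delta s_n$. Hence $y_1=O(M^C\epsilon/K)$ and $y_2=O(M^C/K)$. Where the two corrections contribute to $H$ we have $\kappa\leq1$, so $e^{-\sigma-\zeta}=O(M^CKs_n)$. Their relative contributions are therefore $O(M^C\epsilon)$ and $O(M^Cs_n/\delta)=O(M^C\delta)$. This proves the first estimate in \eqref{eq:H}. The second one and \eqref{eq:Y} follow by integration in $s$. The same argument applies after one $\theta$ derivative, which only involves $\eta_\theta$ and $\zeta_\theta$.

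Finally, (S1)--(S3) give $\nabla_xY^0=O(1/M_0)$, while $Y-Y^0=O(B^CK^{(\alpha-1)/2})$.
\end{proof}

\subsection{The Velocity of the Surfaces}

Let $\nabla^\sharp=\nabla_x+k\nabla_x\phi\,\partial_\theta$. In label coordinates, $\nabla_x\rho\dd y$ becomes $q\dd s$ with
\begin{equation*}
q=HR\,\nabla_xQ-\partial_s(RQ)\,\nabla^\sharp Y=O(B^C).
\end{equation*}
This function is odd in $s$ and supported in $|x|,|s|\leq2$. Let $Y'$ and $q'$ denote values at $(x-x',s',\theta')$. Following \eqref{eq:kernel}, we define $u=u^{\rm near}+u^{\rm far}$ by
\begin{align*}
u^{\rm near}&=\iint\chi(x'/\ell)\,\mc K(x',Y-Y')\,q'\dd x'\dd s',\qquad\theta'=\theta-k\big(\phi(x)-\phi(x-x')\big),\\
u^{\rm far}&=\frac1{2\pi}\iiint\big(1-\chi(x'/\ell)\big)\,\mc K(x',Y-Y')\,q'\dd\theta'\dd x'\dd s'.
\end{align*}
In the first line, $\theta'=\theta-kx_1'+O(B^CK^{(\alpha-1)/2})$. The small complex part of the shift is defined by its Taylor series. By Lemma \ref{l:rules}(ii), the shift at most doubles norms, after a decrease of $\lambda$. The function $u_0(\tau,x):=u^{\rm far}|_{s=0}$ does not depend on $\theta$. We also set
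\begin{equation*}
F=\int_0^sHu,\qquad V=\frac k\gamma(u-u_0)\cdot\nabla_x\phi,\qquad v=\eta^\alpha\eta_\theta.
\end{equation*}

\begin{lemma}\label{l:velocity}
The functions $u^{\rm near}$ and $u^{\rm far}$ are $O(B^C)$ and depend holomorphically on $\mc V\in\mc B(\lambda,r')$. They are independent of $\theta$ for $|x-\bar x|\geq r'+2\ell$. For $|x-\bar x|\leq2r$ and $|s|\leq2s_n$ we have $u-u_0=O(M^C\gamma/k)$, and
\begin{gather}
V=\kappa v+O(M^C\delta^\alpha),\qquad V_\theta=\kappa v_\theta+O(M^C\delta^{\alpha/2})\qquad\text{if }s\in J_3,\label{eq:V}\\
\frac1{Y^\flat(s_n)}\int_0^{s_n}HV\dd s=\eta v+O(M^C\delta).\label{eq:flux}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{STEP 1: the kernel.} We differentiate under the integrals with $x'$ and $s-s'$ fixed, and in the far part with $\theta-\theta'$ fixed as well. Write $Y-Y'=D_0+D_1$, where
\begin{equation*}
D_0=\int_{s'}^sH(x,\cdot,\theta),\qquad D_1=Y(x,s',\theta)-Y'.
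\end{equation*}
By \eqref{eq:lambda0} and \eqref{eq:H}, both $|\arg H|$ and $\|H\|'_{\lambda,|H|}$ are at most $C/M$, in the weighted notation of the Appendix. These two bounds pass to $\pm D_0$ by integration, with weight $|D_0|$.

Next, $D_1/|x'|=O(1/M_0)$. In the near part, this quotient is an average of shifts of a component of $\nabla^\sharp Y$, and $kY_\theta=O(M^C\mu)$. In the far part we use the bound on $\nabla_xY$, the estimate $Y_\theta=O(M^C/K)$ and $|x'|\geq\ell$.

Let $\omega=|x'|+|D_0|$. The function $\mc K(x',\cdot)$ is holomorphic within distance $c\,\omega$ of ${\rm Re}\,D_0$. Lemma \ref{l:rules}(iv) thus gives, for $0\leq\varsigma\leq1$,
\begin{equation}\label{eq:Kbounds}
\begin{gathered}
\mc K(x',D_0+\varsigma D_1)=O(\omega^{1+\alpha-d}),\qquad\partial_y\mc K(x',D_0+\varsigma D_1)=O(\omega^{\alpha-d}),\\
\mc K(x',D_0)=O(|D_0|\,\omega^{\alpha-d}),
\end{gathered}
\end{equation}
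where the right hand sides are understood as weights. Since $|x'|^{1+\alpha-d}$ is locally integrable on $\R^{d-1}$, the first assertion follows. The independence of $\theta$ is clear from the definitions.

\medskip
\textbf{STEP 2: the thin layer limit.} Let $|x-\bar x|\leq2r$ and $|s|\leq2s_n$. We split $q=q^{\rm in}+q^{\rm out}$, with
\begin{equation*}
q^{\rm in}=-\chi\Big(\frac{x-\bar x}{4r}\Big)R'_{\geq n}\nabla^\sharp Y.
\end{equation*}
By \eqref{eq:R} and \eqref{eq:Y}, both $q^{\rm in}$ and $k^{-1}\nabla^\sharp q^{\rm in}$ are $O(\delta^{-C}\mu/B)$. On the support of $q^{\rm out}$, either $|x-\bar x|\geq4r$, or $|s|\geq\frac34s_{n-1}$ and then $|Y|\geq B^{-2}$ by (S2). So $q^{\rm out}$ contributes $O(B^C\ell^{d-1})=O(B^C/K)$ to $u^{\rm near}$.

The kernel of $u^{\rm far}-u_0$ is $Y\int_0^1\partial_y\mc K(x',\varsigma Y-Y')\dd\varsigma$. Here we differentiate with $x',s',\theta'$ fixed. As $Y=O(M^C/K)$ is much smaller than $\ell$, Lemma \ref{l:rules}(iv) bounds this kernel by $M^CK^{-1}(|x'|+|Y'|)^{\alpha-d}$. Hence
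\begin{equation*}
u^{\rm far}-u_0=O(B^C/K)+O\big(\delta^{-C}\mu B^{-1}K^{-1}\ell^{\alpha-1}\big).
\end{equation*}

There remains the near field of $q^{\rm in}$, in which $D_0=O(M^C/K)$ and $D_1=O(M^C\mu|x'|)$. We replace $D_0+D_1$ by $D_0$, and then the source by its value at $x'=0$. By \eqref{eq:Kbounds} and $k/K=\mu$, each replacement changes the integrand by $O(\delta^{-C}\mu^2B^{-1}|x'|^{1+\alpha-d})$. Removing the cut-off $\chi(x'/\ell)$ then costs $O(\delta^{-C}\mu B^{-1}K^{-1}\ell^{\alpha-1})$. Since $K^{-1}\ell^{\alpha-1}\leq\mu\ell^\alpha$, all these errors add up to
\begin{equation*}
O\big(\delta^{-C}\mu^2B^{-1}\ell^\alpha+B^C/K\big)=O\big(\delta^{-C-2g}\mu^{1-\alpha}\gamma/k\big).
\end{equation*}
We fix $a'$ so that this is $O(\delta\gamma/k)$. The $x'$ integral is now given by \eqref{eq:kernel}. Moreover $q^{\rm in}=-kR_n'Y_\theta\,e_1+O(B^{-2})$ by \eqref{eq:R} and \eqref{eq:hier}. We obtain
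\begin{equation}\label{eq:lub}
u-u_0=-c_1k\,e_1\int_\R D_0^{[\alpha]}R_n'(s')\,Y_\theta(x,s',\theta)\dd s'+O(\delta\gamma/k).
\end{equation}

\textbf{STEP 3: the sharp interface limit.} The function $BR_n'$ is $O(\delta^{-3})$ and its support has measure at most $4\delta^3$. On this support, $KY_\theta=\pm\eta_\theta+O(M^C\delta)$. With $\mathsf Y=KY(x,\cdot,\theta)$, \eqref{eq:lub} becomes
\begin{gather*}
\frac k\gamma(u-u_0)=\frac{1+\alpha}{2^{1+\alpha}}\,\eta_\theta I\,e_1+O(M^C\delta),\\
I(s)=\int_0^\infty\Big\{\big(\mathsf Y(s)+\mathsf Y(s')\big)^{[\alpha]}-\big(\mathsf Y(s)-\mathsf Y(s')\big)^{[\alpha]}\Big\}BR_n'(s')\dd s'=O(M^C).
\end{gather*}
By \eqref{eq:Y}, $I=2\eta^\alpha+O(M^C\delta)$ for $|s|\leq3\delta^3$, and $I=(2\eta)^\alpha+O(M^C\delta^\alpha)$ on the rest of $J_3$. Both expansions may be differentiated once in $\theta$ at no cost, because $\partial_\theta\log H=O(M^C)$ implies $\partial_\theta D_0/D_0=O(M^C)$. The resulting coefficients are those of \eqref{eq:kappa}. Differentiating the remainder $O(M^C\delta)$ in the velocity gives $O(M^C\delta\Lambda)=O(M^C\delta^{\alpha/2})$. This proves \eqref{eq:V}. Finally,
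\begin{equation*}
\int_0^{s_n}KHI\dd s=\frac1{1+\alpha}\int_0^\infty\Big\{\big|\mathsf Y(s_n)+\mathsf Y(s')\big|^{1+\alpha}-\big|\mathsf Y(s_n)-\mathsf Y(s')\big|^{1+\alpha}\Big\}BR_n'(s')\dd s'.
\end{equation*}
The right hand side is $(2\eta)^{1+\alpha}/(1+\alpha)+O(M^C\delta)$, which gives \eqref{eq:flux}.
\end{proof}

\subsection{Iterative Scheme}

We wish to solve the slow equations
\begin{equation}\label{eq:slow}
\gamma\sigma_\tau=e^{-\sigma}\D_x\av{Hu},\qquad\gamma Q_\tau=\av u\cdot\nabla_xQ,\qquad\gamma\phi_\tau=u_0\cdot\nabla_x\phi,
\end{equation}
together with the fast equations
\begin{align}
\eta_\tau&=\frac1{Y^\flat}\Big\{\partial_\theta\int_0^{s}HV+\frac1\gamma\big(\D_xF-\eta\D_x\av F\big)\Big\}\Big|_{s=s_n},\label{eq:eta}\\
\zeta_\tau&=\varpi\Big\{V\zeta_\theta+V_\theta+\frac1\gamma\Big(\frac{\D_x(Hu)}H-\frac{\D_x\av{Hu}}{e^\sigma}\Big)\Big\}+(1-\varpi)\kappa(v\zeta_\theta+v_\theta).\label{eq:zetafull}
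\end{align}
As we check in the next paragraph, they make the surfaces move with the fluid wherever the density is not locally constant. The other surfaces only serve as coordinates.

\begin{lemma}\label{l:iteration}
There is a real $\mc V\in\mc B(\lambda_0/2,3r/2)$ that solves \eqref{eq:slow}--\eqref{eq:zetafull} up to errors bounded by $e^{-4\Lambda}$. At $\tau=L$, the functions $\av{\tilde\eta},\tilde\zeta,\tilde\sigma,\tilde Q,\tilde\phi$ vanish.
\end{lemma}

\begin{proof}
Let $\mc V\in\mc B(\lambda,r')$. The right hand sides of \eqref{eq:eta} and \eqref{eq:zetafull} vanish for $|x-\bar x|\geq r'+2\ell$, because there $\eta=1$, $\zeta=0$ and nothing depends on $\theta$. Elsewhere Lemma \ref{l:velocity} applies. Since $He^{-\sigma}=O(M^C)$ and $\nabla_x\log H=O(B^C)$, the terms containing $1/\gamma$ are $O(B^C/\gamma)$. The fast equations therefore take the form
\begin{equation*}
\eta_\tau=(\eta v)_\theta+O(M^C\delta^{\alpha/2}),\qquad\zeta_\tau=\kappa(v\zeta_\theta+v_\theta)+O(M^C\delta^{\alpha/2}).
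\end{equation*}
Without the remainders, they are solved by $(h,\zeta^0)$. We linearize around this solution and write the whole system as $\mc L\mc V=\mc N(\mc V)$, where
\begin{equation*}
\mc L\mc V=\Big(\tilde\eta_\tau-(h^{1+\alpha}\tilde\eta)_{\theta\theta},\ \ \tilde\zeta_\tau-\kappa p_\theta\tilde\zeta_\theta-\kappa\zeta^0_\theta(h^\alpha\tilde\eta)_\theta-\kappa(h^\alpha\tilde\eta)_{\theta\theta},\ \ \tilde\sigma_\tau,\ \ \tilde Q_\tau,\ \ \tilde\phi_\tau\Big).
\end{equation*}
The quadratic terms are $O(M^C\epsilon^2)$, as they only involve derivatives controlled by $\tn\cdot$. So the first two components of $\mc N$ are $O(M^C\delta^{\alpha/2})$. The last three are $O(B^CK^{\alpha-1})$.

We invert $\mc L$ with zero data at $\tau=0$ for $\tilde\eta-\av{\tilde\eta}$, and zero data at $\tau=L$ for everything else. The operator is triangular, so Lemma \ref{l:linear} gives
\begin{equation*}
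\tn{\mc L^{-1}\mc N(\mc V)}_{\lambda'}\leq M^C\Lambda^\iota\delta^{\alpha/2}+B^CK^{(\alpha-1)/2}\leq M^C\delta^{3\alpha/8}\leq\frac\epsilon{100},\qquad\lambda'=\lambda-\frac{\lambda_0}{4\Lambda}.
\end{equation*}
The inversion acts pointwise in $z$ and respects the support conditions. Hence $\mc L^{-1}\mc N$ maps $\mc B(\lambda,r')$ holomorphically into $\mc B(\lambda',r'+2\ell)$. By Cauchy's estimate on complex lines, it is $e^{-4}$-Lipschitz from $\tn\cdot_\lambda$ to $\tn\cdot_{\lambda'}$ on the ball of radius $\epsilon/100$. In the same way, $\mc N$ is $1$-Lipschitz from $\tn\cdot_\lambda$ to $L^\infty$ there.

Set $\mc V_0=0$ and $\mc V_{i+1}=\mc L^{-1}\mc N(\mc V_i)$. The iterates are real. After $\Lambda+2$ steps we still have $\lambda\geq\lambda_0/2$ and $r'\leq3r/2$. The error for $\mc V_{\Lambda+1}$ is $\mc N(\mc V_\Lambda)-\mc N(\mc V_{\Lambda+1})$, which is bounded by $e^{-4\Lambda}$.
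\end{proof}

\subsection{Proof of Proposition \ref{p:stage}}

With $\mc V$ from Lemma \ref{l:iteration}, we let $\bar Q=Q$, and let $\bar Y$, $\bar H=e^{\bar\sigma}$ be the values of $Y$, $H$ at $\theta=k\phi(\tau,x)$. By \eqref{eq:H}, $|\bar\sigma|\leq M^C$, and each derivative costs at most a multiple of $kB^C$. So $\bar Y,\bar Q,S,\bar\rho$ and $\bar U$ are tame.

\medskip
\textbf{STEP 1: averaging.} By \eqref{eq:kernel}, $\bar u$ is given by the formula for $u$ at $\theta=k\phi(x)$, except that in the far part $\theta'$ equals $k\phi(x-x')$ instead of being averaged. For fixed $\theta'$, the far integrand has $x'$ derivatives of order $N$ bounded by $K^C(C'/\ell)^NN!^g$, with $C'=C'(g)$. Indeed $\mc K$ is analytic at scale $\ell$ on its support, $\nabla_xY=O(1)$, and $\ell\leq B^{-C}$.

We expand this integrand in a Fourier series in $\theta'$. We take $\phi(x-x')$ as a new variable in place of $x_1'$, which preserves the form of the bounds since $\nabla_x\phi=e_1+O(1/B)$. After $N=\lceil1/\delta\rceil$ integrations by parts, the mode $j\neq0$ contributes at most
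\begin{equation}\label{eq:phase}
K^C\Big(\frac{C'N^g}{|j|k\ell}\Big)^N\leq j^{-2}e^{-1/\delta},
\end{equation}
because $k\ell=\delta^{-2g}$ and $\log K\leq1/\delta$. Thus $\bar u-u|_{\theta=k\phi}$ is negligible.

Next, $F-\av F$ is negligible for $|s|\geq\frac34s_{n-1}$. To see this we may assume $|x-\bar x|\leq2r$. For these labels $Y=Y^\flat$ does not depend on $\theta$, so neither does the far part of $F$. Write $\mc K=\partial_y\mc G$ with $\mc G$ even in $y$. As $q$ is odd in $s$, the near part of $F$ is $\iint\chi(x'/\ell)\mc G(x',Y-Y')q'$. Only labels $|s'|\leq\delta$ contribute a function of $\theta$, and for those $|Y-Y'|\geq B^{-3}$. So \eqref{eq:phase} applies again. Differentiating in $s$ shows that $u-\av u$ is also negligible for these labels.

\medskip
\textbf{STEP 2: proof of (ii).} Incompressibility and $\bar U_d|_{y=0}=0$ give
\begin{equation*}
-\bar H\,(\partial_tS+\bar U\cdot\nabla S)=\partial_t\bar Y+\D_x\int_0^s\bar H\bar u.
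\end{equation*}
By STEP 1 and the equation for $\phi$, the right hand side is, up to a negligible error, the value at $\theta=k\phi$ of
\begin{equation*}
\mc W=-\gamma Y_\tau+\D_xF+\gamma\,\partial_\theta\int_0^sHV.
\end{equation*}
In what follows, equalities hold up to negligible errors. By \eqref{eq:slow}, $\gamma Y^\flat_\tau=\D_x\av F$. Together with STEP 1, this gives $\mc W=0$ if $|x|\geq1/2$ or $|s|\geq\frac34s_{n-1}$; note that $\gamma\int_0^sHV=k(F-u_0Y)\cdot\nabla_x\phi$. Equation \eqref{eq:eta} gives $\mc W=0$ at $s=\pm s_n$, and $\mc W$ vanishes at $s=0$. On $J_2$, where $\varpi=1$ and $H=e^{\sigma+\zeta}$, equation \eqref{eq:zetafull} gives $\partial_s\mc W=0$. Hence $\partial_tS+\bar U\cdot\nabla S$ is negligible on $\Sigma$. Now
\begin{equation*}
f=R\,(\partial_t\bar Q+\bar u\cdot\nabla_x\bar Q)+\partial_s(R\bar Q)\,(\partial_tS+\bar U\cdot\nabla S).
\end{equation*}
The first term is supported in $|x|\geq1$ and is negligible by \eqref{eq:slow}. The second is supported in $\Sigma$.

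Lemma \ref{l:velocity} gives $|u|+|\nabla_xu|\leq B^C\leq\gamma$. It also gives $k|u_\theta|\leq M^C\gamma$ on $J_2$, since $\sup|f_\theta|\leq M^C\|f\|_{\lambda_0/4}$ for any $f$. On the rest of $\Sigma$, $u_\theta$ is negligible. This proves (ii).

\medskip
\textbf{STEP 3: proof of (iii) and (iv).} We have $\nabla\bar\rho=\bar H^{-1}\partial_s(R\bar Q)(-\nabla_x\bar Y,1)+(R\nabla_x\bar Q,0)$. This equals $G(-\nabla_x\bar Y,1)$ if $|x|\leq1$ and $|s|\leq\frac34s_{n-1}$. Elsewhere $\bar H\geq1/(2B)$ by (S2), which gives the first bound in (iii).

On the support of $R'_{\geq n}$ we have $|\bar Y|\leq M^C|s|\bar H$. This follows from \eqref{eq:H} and (S3), because $\zeta^0$ is independent of $s$ for $|s|\leq3\delta^3$, is at most $C\log M$, and is at least $-C\log M$ near $\pm s_n$. On the support of $R_i'$, $i\geq n$, it follows that $\delta_i^3\bar H\geq M^{-C}\delta_i|\bar Y|$. Since ${\rm d}y=\bar H\dd s$, the $i$-th pair contributes to the $L^{1/\alpha}_y$ norm at most
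\begin{equation*}
CB_i^{-1}\sup|\nabla_x\bar Y|^2(\delta_i^3\bar H)^{\alpha-1}\leq M^CB_i^{-1}\delta_i^{\alpha-1}\sup|\nabla_x\bar Y|^2|\bar Y|^{\alpha-1}.
\end{equation*}
If $|x-\bar x|\leq2r$, then $|\nabla_x\bar Y|\leq M^Ck|\bar Y|$ and $|\bar Y|\leq M^C/K$. Otherwise $|\nabla_x\bar Y|\leq B^C|\bar Y|$. The last supremum is thus at most $M^Ck^2K^{-1-\alpha}+B^C\leq M^CB\gamma$. Summing over $i\geq n$ proves (iii).

For (iv), note that $\bar\rho(\bar x,0)=0$ and $\bar\rho(\bar x,\bar Y(\bar x,2s_n))\geq1/B$, and use \eqref{eq:Y}.

\medskip
\textbf{STEP 4: proof of (i).} At $\tau=L$ we have $\sigma=\sigma^0$, $Q=Q^0$, $\zeta=\kappa\log h(L)$ and $\av\eta=1$. The weight in \eqref{eq:norm} gives $|\eta_\theta|\leq M^Ce^{-\nu L}=M^Ce^{-M}$. Hence $|\bar Y-Y^0|\leq M^Ce^{-M}$. At that time, the $C^m$ norms of $\bar Y,Y^0,1/\bar H,e^{-\sigma^0}$ are at most $C_mE_{n-1}^{C_m}$. Interpolation gives the assertion at $t_n$.

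It remains to check (S1)--(S4) at $\tau=0$. Composition of Gevrey functions gives (S1), with constant $K^2\leq B_{n+1}$. By \eqref{eq:H},
\begin{equation*}
|\bar\sigma-\sigma^0-\zeta^0|\leq M^C\epsilon\leq1/(2M).
\end{equation*}
Then (S2) follows from Proposition \ref{p:PME}(iv), since $\kappa\leq1$ for $|s|\geq s_n/2$, $\zeta^0=0$ for $|x|\geq1/2$, and $M_{n-1}^{C_0}+C\log M\leq\log B_{n+1}$. For the new point, we move $\bar x$ by at most $C/k$ in the direction $e_1$ so that $k\phi=\theta_*$ modulo $2\pi$. There $\xi=1$, so $\bar\sigma\leq1-cM^{1/8}\leq-M^{1/9}$ at $s=0$, which is (S4). Finally, $|\bar Y-Y^0|+|\nabla_x(\bar Y-Y^0)|\leq M^C\mu\leq1/M$ at all times, and $\zeta^0$ is independent of $s$ for $|s|\leq\delta_{n+1}$. This gives (S3) and ends the proof. \qed

\section{Backward Stability and Blow-Up}\label{s:stab}

Starting from \eqref{eq:first} and $t_1=0$, Proposition \ref{p:stage} provides approximate solutions $\bar\rho_n$ on consecutive intervals $[t_n,t_{n+1}]$. By \eqref{eq:hier}, $t_{n+1}-t_n\leq1/B_n$, so $t_n$ increases to a finite limit $T$. The gradient of $\bar\rho_n$ is supported on the set of labels
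\begin{equation*}
Z=\{|x|\leq2,\ |s|\leq2\}\cap\big(\{|x|\geq1\}\cup\{s\in\supp R'\}\big).
\end{equation*}
Below, distances to $Z$ are measured in the label coordinates $(x,S)$ of the stage under consideration. The $4\delta^4$-neighborhood of $Z$ lies in $\Sigma$.

\subsection{Stability Estimates}

\begin{prop}\label{p:stab}
For each $m\geq2$ there is $n(m)$, with $n(2)=1$, such that the following holds for $n\geq n(m)$. Let $\rho(t_{n+1})\in C^\infty_c$ be odd in $y$, with gradient supported within $\delta^4$ of $Z$, and assume that $\|(\rho-\bar\rho_n)(t_{n+1})\|_{C^m}\leq e^{-2\Lambda}$. Then the solution of \eqref{eq:main} with this final value is smooth on $[t_n,t_{n+1}]$, its gradient is supported within $2\delta^4$ of $Z$, and $\|\rho-\bar\rho_n\|_{C^m}\leq e^{-\Lambda}$.
\end{prop}

\begin{proof}
We choose $n(m)$ so that each factor $C_mE^{C_m}$ below is at most $e^{\Lambda/10}$. For $m=2$, this holds for all $n$ when $M_0$ is large. The equation is reversible, so (A) applies backward in time. It is therefore enough to assume that $w=\rho-\bar\rho_n$ satisfies $\|w\|_{C^m}\leq e^{-\Lambda}$ and is supported in $\{|x|,|y|\leq3\}$ on some interval $[t,t_{n+1}]$, and to improve both properties. With $W=U[w]$ and $D_t=\partial_t+(\bar U+W)\cdot\nabla$, we have
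\begin{equation}\label{eq:w}
D_tw=-W\cdot\nabla\bar\rho-f.
\end{equation}

\textbf{STEP 1: trajectories.} By Proposition \ref{p:stage}(ii), $D_tS$ and its gradient are bounded by $e^{-\Lambda/2}$ on $\Sigma$. As long as a trajectory is in $\Sigma$, its labels thus move by at most $B^CL/\gamma\leq\delta^4$ in total. This proves the assertion on the support. It also shows that a trajectory meeting $\supp\nabla w$ stays in $\Sigma$.

Let $X$ be a vector carried by the linearized flow along such a trajectory, and let $X_S=X\cdot\nabla S$. Then
\begin{equation*}
\dot X_S=X\cdot\nabla D_tS,\qquad\dot X_h=(X_h\cdot\nabla_x)\bar u+X_S\,\partial_s\bar u+(X\cdot\nabla)W_h.
\end{equation*}
The quantity $|X_h|+(1+\sup|\partial_s\bar u|)|X_S|$ is comparable to $|X|$ up to a fixed power of $E$, and its logarithmic derivative is bounded by $M^C\gamma$. Since $\exp(M^CL)\leq E$, the linearized flow and its inverse are bounded by a fixed power of $E$ on these trajectories.

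\medskip
\textbf{STEP 2: weighted energy.} Incompressibility gives $\partial_y\bar U\cdot\nabla S=-\partial_yS\,\D_x\bar u$. As $D_t\partial_yS=\partial_yD_tS-\partial_y(\bar U+W)\cdot\nabla S$ and $G$ is supported in $\Sigma$, we get $|D_tG|\leq M^C\gamma(1+G)$. Set
\begin{equation*}
\mc E=\int\frac{w^2}{1+G},\qquad\mc D=\|W\|^2_{\dot H^{\alpha/2}}=-\int wW_d.
\end{equation*}
By Proposition \ref{p:stage}(iii), $W\cdot\nabla\bar\rho$ differs from $(1+G)W_d-G\,W_h\cdot\nabla_x\bar Y$ by at most $B^C|W|$. Equation \eqref{eq:w} therefore gives
\begin{equation*}
-\mc E'+2\mc D\leq2\mc E^{1/2}\Big(\big\|G^{1/2}|\nabla_x\bar Y|\,W\big\|_{L^2}+B^C\|W\|_{L^2(\supp w)}+\|f\|_{L^2}\Big)+M^C\gamma\,\mc E.
\end{equation*}
The Sobolev embedding in $\R^d$ gives $\|W\|^2_{L^2(\supp w)}\leq C\mc D$. H\"older's inequality and the embedding $\dot H^{\alpha/2}(\R)\subset L^{2/(1-\alpha)}(\R)$ in the variable $y$ give
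\begin{equation*}
\int G|\nabla_x\bar Y|^2|W|^2\leq C\big\|G|\nabla_x\bar Y|^2\big\|_{L^\infty_xL_y^{1/\alpha}}\,\mc D\leq M^C\delta^{\alpha-1}\gamma\,\mc D.
\end{equation*}
Hence $-\mc E'\leq M^C\delta^{\alpha-1}\gamma\,\mc E+\|f\|_{L^2}^2$. The Gr\"onwall exponent over the whole stage is $M^C\delta^{\alpha-1}L\leq\Lambda/10$, because $\Lambda\geq\delta^{-1+\alpha/2}$. We conclude that $\|w\|_{L^2}\leq e^{-7\Lambda/4}$.

\medskip
\textbf{STEP 3: derivatives.} Differentiate \eqref{eq:w} $m$ times, and evaluate $\nabla^mw$ on $m$ vectors carried by the linearized flow. This removes the terms containing $\nabla(\bar U+W)\nabla^mw$. By STEP 1, with suprema taken over $[t,t_{n+1}]$,
\begin{equation*}
\sup\|w\|_{C^m}\leq C_mE^{C_m}\Big(e^{-2\Lambda}+\sup\big(\|w\|_{C^{m-1}}+\|W\|_{C^m}\big)\Big).
\end{equation*}
Using \eqref{eq:interp} and STEP 2, we find $\sup\|w\|_{C^m}\leq C_mE^{C_m}e^{-7\Lambda/4}\leq e^{-3\Lambda/2}$. This closes the argument.
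\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

\textbf{STEP 1: exact solutions.} For $N\geq1$, let $\rho^N$ be the solution of \eqref{eq:main} with $\rho^N(t_{N+1})=\bar\rho_N(t_{N+1})$. We claim that Proposition \ref{p:stab} applies to it for every $n$ with $n(m)\leq n\leq N$. This is clear for $n=N$. Suppose that it applies at stage $n>n(m)$. By Proposition \ref{p:stage}(i) and $b>a$, after increasing $n(m)$ (or $M_0$ when $m=2$), we have
\begin{equation*}
\|(\rho^N-\bar\rho_{n-1})(t_n)\|_{C^m}\leq e^{-\Lambda_n}+e^{-M_n/3}\leq e^{-2\Lambda_{n-1}}.
\end{equation*}
The two label functions at time $t_n$ differ by at most $\delta_n^4$. So $\nabla\rho^N(t_n)$ is supported within $3\delta_n^4\leq\delta_{n-1}^4$ of $Z$ in the labels of stage $n-1$. The claim follows by descending induction.

With $m=2$, we see that $\rho^N$ is smooth on $[0,t_{N+1}]$ and supported in a fixed ball, and that
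\begin{equation}\label{eq:close}
\|\rho^N-\bar\rho_n\|_{C^2}\leq1\qquad\text{on }[t_n,t_{n+1}],\quad1\leq n\leq N.
\end{equation}

\textbf{STEP 2: compactness.} Fix $m$ and $n\geq n(m)$. By STEP 1, the sequence $(\rho^N(t_n))_{N\geq n}$ is bounded in $C^m$, hence in $H^m$. Since $\|\nabla U[\rho]\|_{H^{m-1}}\leq C\|\rho\|_{H^m}$, the usual commutator estimate gives
\begin{equation*}
\Big|\frac{\rm d}{{\rm d}t}\|\rho^N\|_{H^m}\Big|\leq C_m\big(\|\nabla U[\rho^N]\|_{L^\infty}+\|\nabla\rho^N\|_{L^\infty}\big)\|\rho^N\|_{H^m}.
\end{equation*}
By \eqref{eq:close}, $(\rho^N)$ is then bounded in $H^m$ on all of $[0,t_n]$. The equation bounds the time derivatives. A subsequence thus converges in $C^\infty([0,T[\times\R^d)$ to a solution $\rho$ of \eqref{eq:main}. In particular $\rho(0)\in C^\infty_c(\R^d)$.

\medskip
\textbf{STEP 3: blow-up.} The limit satisfies \eqref{eq:close} for every $n$. Let $K_n$ be the value of $K$ at stage $n$. For $t\in[t_n,t_{n+1}]$, Proposition \ref{p:stage}(iv) gives
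\begin{equation*}
\|\rho(t)\|_{C^\varepsilon}\geq\frac{K_n^\varepsilon}{B_nM_n^C}-C\geq M_n^{-C}\exp\big(\varepsilon M_{n-1}^{1/9}-M_{n-1}^{1/20}\big)-C,
\end{equation*}
which tends to $+\infty$ with $n$. By uniqueness, $-\rho$ is the solution of \eqref{eq:ST} given by (A) for the datum $\rho_0=-\rho(0)$. Each space in (A) embeds in a H\"older space, so the lifespan is $T$. If $\|\nabla u\|_{L^\infty}$ were integrable on $[0,T[$, then $\nabla\rho$ would stay bounded, which is false. The divergence of the second integral in the Theorem follows from the last criterion in (A). \qed

\appendix

\section{Appendix: Majorant Norms and Linear Equations}

\subsection{A Schauder Estimate}

\begin{lemma}\label{l:Schauder}
Let $f_\tau=A_2f_{\theta\theta}+A_1f_\theta+A_0f+F$ on $\T$, with $A_2\geq M^{-C}$ and $\sup_\tau\|A_i\|_{C^\iota}\leq M^C$. Then, on any time interval starting at $0$,
\begin{equation*}
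\sup_\tau\|f\|_{C^{2+\iota}}\leq M^C\Big(\|f(0)\|_{C^{2+\iota}}+\sup_\tau\|F\|_{C^\iota}+\sup_\tau\|f\|_{H^{-1}}\Big).
\end{equation*}
\end{lemma}

\begin{proof}
For the heat equation on $\R$, the spatial H\"older seminorms satisfy the classical estimate $\sup_\tau[f_{\theta\theta}]_\iota\leq C[f_{\theta\theta}(0)]_\iota+C\sup_\tau[F]_\iota$, which requires no regularity in time (see \cite{Brandt,KP}). A change of time extends it to a coefficient $A_2(\tau)$, with constant $M^C$. We localize $f$ to intervals of length $M^{-C'}$ and freeze $A_2$ in $\theta$. For $C'$ large, the top order error is absorbed. The other errors are bounded by $M^C\|f\|_{C^2}$, and we interpolate this norm between $C^{2+\iota}$ and $H^{-1}$.
\end{proof}

\subsection{Majorant Norms}

We use the notation of \eqref{eq:norm}. Given a positive weight $\omega$, we define $\|f\|_{\lambda,\omega}$ and $\|f\|'_{\lambda,\omega}$ by replacing $|f_{\beta,j}|$ with $|f_{\beta,j}|/\omega$. The weight is not differentiated. If $f$ depends on integration variables, they are included in the suprema, so weighted bounds can be integrated.

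\begin{lemma}\label{l:rules}
Let $0<\lambda'<\lambda\leq1$.
\begin{enumerate}[(i)]
\item $\|f_1f_2\|_{\lambda,\omega_1\omega_2}\leq\|f_1\|_{\lambda,\omega_1}\|f_2\|_{\lambda,\omega_2}$, and $\|f\|'_\lambda\leq\lambda\|f\|_1$.
\item $\|\partial_\theta^if\|_{\lambda'}\leq i!\,((\lambda-\lambda')\min\varrho)^{-i}\|f\|_\lambda$ and $\|\partial_zf\|_{\lambda'}\leq C(g)B^{10}(\lambda-\lambda')^{-g}\|f\|_\lambda$.
\item On $\{|s-s_*|\leq l\}$ we have $\|\int_{s_*}^sf\|_\lambda\leq(l+B^{-10})\|f\|_\lambda$.
\item Assume that $\|f\|'_{\lambda,\omega}\leq1$, and that at each point $\Phi$ is holomorphic and bounded by $\omega_1$ on the disc of radius $2\omega$ centered at the value of $f$. Then $\|\Phi(f)\|_{\lambda,\omega_1}\leq2$. Moreover $\|e^f\|'_{\lambda,|e^f|}\leq\exp(\|f\|'_\lambda)-1$ for any $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Leibniz's formula reads
\begin{equation}\label{eq:Leibniz}
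(f_1f_2)_{\beta,j}=\sum_{\beta',j'}\binom\beta{\beta'}^{1-g}(f_1)_{\beta',j'}(f_2)_{\beta-\beta',j-j'},
\end{equation}
and $\mathsf w_j\leq\mathsf w_{j'}\mathsf w_{j-j'}$. This gives (i). Points (ii) and (iii) follow by shifting indices. For (iv), expand $\Phi$ around the value of $f$ at the point considered. Its $i$-th coefficient is at most $\omega_1(2\omega)^{-i}$, so by \eqref{eq:Leibniz} the $i$-th term contributes at most $2^{-i}$. The exponential is treated in the same way.
\end{proof}

\subsection{Transport and Parabolic Equations}

Here $h$, $p$ and $\kappa(s)$ are the functions of Section \ref{s:stage}. The first estimate below gains a derivative from the variation of the radius $\varrho$, as in the Cauchy--Kovalevskaya theorem.

\begin{lemma}\label{l:linear}
If $C_*$ is large enough, the following hold for $0<\lambda\leq1$.
\begin{enumerate}[(i)]
\item The solution of $f_\tau-\kappa p_\theta f_\theta=F$ with $f(L)=0$ satisfies $\|f\|_\lambda+\|f_\theta\|_\lambda\leq M^C\lambda^{-1}\|F\|_\lambda$.
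\item The solution of $f_\tau-(h^{1+\alpha}f)_{\theta\theta}=F$ with $\av f(L)=0$ and $(f-\av f)(0)=0$ satisfies
\begin{equation*}
\sum_{i\leq2}\|\partial_\theta^if\|_\lambda\leq M^C\lambda^{-1}\|F\|_\lambda^{1-\iota}\big(\|F\|_\lambda+\|F_\theta\|_\lambda\big)^\iota.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be $\kappa p_\theta$ or $h^{1+\alpha}$, and let $\varrho_\pm$ be the maximum and minimum of $\varrho$. We use Proposition \ref{p:PME}(iii) and $\|\xi\|_1'+\|\kappa\|_1'\leq B^{-5}$. In the sum defining $\|A\|_\lambda$, the terms with $\beta\neq0$ add up to at most $\lambda/B$. For $i=1,2$, those with $\beta=0$ and $j\geq i$ add up to at most $\lambda M^C\varrho_+^i$, where $C$ does not depend on $C_*$. The absorptions below are first made on the finite sums over $|\beta|+j\leq N$, on which the estimates close.

\medskip
(i) By \eqref{eq:Leibniz}, the function $\hat f=\mathsf w_jf_{\beta,j}$ solves
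\begin{equation*}
(\partial_\tau-A\partial_\theta)\hat f=\Big\{j\Big(\frac1{\tau+\tau_0}+\kappa p_{\theta\theta}\Big)+\frac{\mathsf w_j'}{\mathsf w_j}\Big\}\hat f+\mathsf w_jF_{\beta,j}+\mc R_{\beta,j},
\end{equation*}
where $\sum\sup|\mc R_{\beta,j}|\leq\lambda M^C\varrho_+^2\|f_\theta\|_\lambda$. By Proposition \ref{p:PME}(i) and $\kappa\leq2$, the bracket is at least $j/(6L)$. We integrate along characteristics from $\tau=L$ downward and obtain
\begin{equation*}
X:=\sum_{\beta,j}(1+j)\sup\mathsf w_j|f_{\beta,j}|\leq CL\big(\|F\|_\lambda+\lambda M^C\varrho_+^2\|f_\theta\|_\lambda\big).
\end{equation*}
Now $\|f_\theta\|_\lambda\leq X/(\lambda\varrho_-)$, and $\varrho_+^2/\varrho_-\leq M^{C-C_*}$. The last term is absorbed when $C_*$ is large.

\medskip
(ii) The mean is $\av f=-\int_\tau^L\av F$. The function $\mathring f=f-\av f$ solves the same equation, with source $\mathring F=F-\av F+A_{\theta\theta}\av f$. Each $\mathring f_{\beta,j}$ is mean free, vanishes at $\tau=0$, and solves this equation with source
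\begin{equation*}
\mathring F_{\beta,j}+\lambda\varrho'\,\partial_\theta\mathring f_{\beta,j-1}+\partial_\theta^2\big((A\mathring f)_{\beta,j}-A\mathring f_{\beta,j}\big),
\end{equation*}
the middle term being absent for $j=0$. Let $X=\sum\sup e^{\nu\tau}\|\mathring f_{\beta,j}\|_{C^{2+\iota}}$. Proposition \ref{p:PME}(ii) gives
\begin{equation*}
X\leq M^C\sum_{\beta,j}\sup e^{\nu\tau}\|\mathring F_{\beta,j}\|_{C^\iota}+M^{C-C_*}X,
\end{equation*}
and the last term is absorbed. For $j=0$, we have $\|\mathring F_{\beta,0}\|_{C^\iota}\leq C(\lambda\varrho_-)^{-1}\|\mathring F_{\beta,1}\|_{L^\infty}$ because $\mathring F$ is mean free. For $j\geq1$, we interpolate $C^\iota$ between $L^\infty$ and $C^1$ and apply H\"older's inequality to the sum. This gives the stated bound.
\end{proof}

\end{document}
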